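# The Guralnick–Thompson conjecture in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Guralnick's 2003 conjecture on monodromy groups of covers of curves in characteristic $p$. For each $g$, apart from finitely many exceptions, every composition factor of the monodromy group of a separable cover of genus $g$ is cyclic, alternating, or of Lie type in characteristic $p$. Arbitrary wild ramification is allowed, and the exceptional set is independent of $p$. The conjecture follows from an explicit lower bound for the genus.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. Curves are smooth, projective and connected over $k$. A *cover* $X\to Y$ is a finite separable morphism of curves. Its *genus* is $g(X)$, and its *monodromy group* is the Galois group of its Galois closure. A *cross-characteristic group* is a finite simple group of Lie type in characteristic $r\ne p$.

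### Previous results

Guralnick and Thompson [GT] conjectured that, over $\mathbb C$, only finitely many simple groups other than cyclic and alternating groups occur as composition factors of monodromy groups of covers of a given genus. After work of many authors, Frohardt and Magaard [FM] completed the proof. It also applies to tame covers in characteristic $p$. Much finer results are now known in characteristic zero [NZ].

Wild covers behave differently: $\mathrm{PGL}_2(p^a)$ acts on $\mathbb P^1$ for every $a$. Guralnick conjectured that only finitely many *cross-characteristic* groups occur as composition factors in a given genus ([G, Conjecture 1.6]; see also [B, Conjecture 4.12]). He proved this for groups of bounded rank [G, Theorem 1.5]. To my knowledge this is the best previous result for arbitrary covers, and the case of classical groups of unbounded rank has remained open.

### New results

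For a nonabelian finite simple group $S$, let $\mu(S)$ be the least index of a proper subgroup. The constants $c,C_0>0$ below are absolute. In particular, they do not depend on $p$.

**Theorem A.** *Let $S$ be a cross-characteristic group with $|S|\ge C_0$. If $S$ is a composition factor of the monodromy group of a cover $X\to Y$, then*
$$g(X)\ \ge\ c\,\frac{\mu(S)}{(\log|S|)^{12}}.$$

**Corollary B (Guralnick's conjecture).** *For each $g\geq 0$ there is a finite set $\mathcal E(g)$ of simple groups with the following property. For every $p$, each composition factor of the monodromy group of a cover of genus at most $g$ in characteristic $p$ is cyclic, alternating, of Lie type in characteristic $p$, or in $\mathcal E(g)$.*

For almost simple groups we control every irreducible representation. Below, $H^1(Z)$ is $\ell$-adic cohomology with $\ell\neq p$, and we identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$.

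**Theorem C.** *Let $S$ be a cross-characteristic group with $|S|\ge C_0$, and let $S\le G\le \operatorname{Aut}(S)$. Suppose $G$ acts faithfully on a curve $Z$, and put $\Delta=(2g(Z)-2)/|G|$. Then $\Delta\ge c(\log|S|)^{-12}$. Every irreducible character $\chi$ of $G$ that is nontrivial on $S$ occurs in $H^1(Z)$ with multiplicity between $c\Delta\chi(1)$ and $2\Delta\chi(1)$.*

The exponent 12 is not optimized, but the denominator in Theorem A cannot be replaced by a constant (§8).

### Method

The starting point is the argument by which Duque-Rosero and Voight [DV, §4] bound the level of a triangular modular curve in terms of its genus. They insert two estimates into the Riemann–Hurwitz formula: nonidentity elements have few fixed points, and a hyperbolic orbifold has Euler characteristic at most $-1/42$. The same scheme underlies [GT].

Both estimates fail in our setting. Wild ramification destroys the gap $1/42$, and elements with a large eigenspace can fix a positive proportion of the points. We replace both using the Grothendieck–Ogg–Shafarevich formula for tensor powers of $\operatorname{End}(V)$, where $V$ is the natural module, of dimension $d$.

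- The fourth tensor power gives a gap of size $d^{-24}$.
- The thirteenth bounds the ramification carried by elements with a large eigenspace, with an error smaller than that gap.

The second step is a wild analogue of the use of Scott's inequality in [FM].

The symbols $\ll,\gg,\asymp$ have absolute implied constants, and $\mathbb E$ denotes an average.

## 2. Two forms of the Riemann–Hurwitz formula

Let a finite group $G$ act faithfully on a curve $Z$, and put $h=g(Z/G)$. Let $G_{z,i}$, for $z\in Z$ and $i\ge0$, be the lower ramification groups. Each is *of inertia type*: it has the form $P\rtimes C$, with $P$ a $p$-group and $C$ cyclic of order prime to $p$. For $x\neq1$ put
$$L(x)=\#\{(z,i):x\in G_{z,i}\}.$$
This number depends only on the automorphism $x$ of $Z$. The Riemann–Hurwitz formula says
$$\Delta_G:=\frac{2g(Z)-2}{|G|}=2h-2+\frac1{|G|}\sum_{x\ne1}L(x)=2h-2+\sum_y\delta_y. \tag{1}$$
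Here $y$ runs over the branch points, and $\delta_y=\sum_{i\geq 0}(|G_{z,i}|-1)/|G_{z,0}|$ for any $z$ above $y$.

For a class function $f$ on $G$, define
$$E_G(f)=\Delta_Gf(1)-\frac1{|G|}\sum_{x\ne1}L(x)f(x).$$
By the Lefschetz formula, $E_G(f)$ is the inner product of $f$ with the virtual character $H^1(Z)-2\cdot1_G$ [S, VI §4]. Since $H^1(Z/H)=H^1(Z)^H$, we have the following properties.

- **(E1)** If $f$ is the permutation character of $G/H$, then $E_G(f)=2g(Z/H)-2$. If $f$ is a nontrivial irreducible character, then $E_G(f)$ is its multiplicity in $H^1(Z)$.
- **(E2)** $E$ is unchanged by induction from a subgroup, and by inflation from a quotient $G/K$ acting on $Z/K$.
- **(E3)** If $f\le f'$ are real and $f(1)=f'(1)$, then $E_G(f)\ge E_G(f')$.

Now let $W\neq0$ be a $G$-module over a finite field of characteristic $r\ne p$. For $J\le G$ put
$$b_W(J)=\frac{|J|\dim W^J}{\dim W}-1.$$

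**Lemma 1.** *With $W_G$ denoting coinvariants,*
$$\frac1{|G|}\sum_{z,i}b_W(G_{z,i})\le\Delta_G+\frac{\dim W^G+\dim W_G}{\dim W}.$$

*Proof.* Regard $W$ as a locally constant sheaf on the complement of the branch locus, and let $j$ be the inclusion of this open set in $Z/G$. The Grothendieck–Ogg–Shafarevich formula [M, V.2.12], which allows $r$ to divide $|G|$, gives
$$-\chi(Z/G,j_*W)=(2h-2)\dim W+\frac1{|G|}\sum_{z,i}|G_{z,i}|\operatorname{codim}W^{G_{z,i}}.$$
The left side is at least $-h^0-h^2=-\dim W^G-\dim W_G$. Divide by $\dim W$ and use (1). ∎

## 3. Character ratios

For a nonabelian simple group $S$, let $D(S)$ be the least degree of a nontrivial irreducible character. Then $\mu(S)>D(S)\ge3$ and $\mu(S)\ge5$. For $s\in S$ and $a\in\operatorname{Aut}(S)$ define
$$\kappa(s)=\max_{1\ne\theta\in\operatorname{Irr}(S)}\frac{|\theta(s)|}{\theta(1)},\qquad \varphi(a)=\Big(\mathbb E_{s\in S}\,\kappa(a^{-1}a^s)\Big)^{1/2}.$$
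Thus $\varphi$ is a class function on $\operatorname{Aut}(S)$, with $0\le\varphi\le1$ and $\varphi(1)=1$.

**Lemma 2.** *Let $S$ be normal in a finite group $H$, and let $\chi$ be a character of $H$ whose restriction to $S$ has no trivial constituent. If $x\in H$ induces the automorphism $a$ of $S$, then $|\chi(x)|\le\varphi(a)\chi(1)$.*

*Proof.* Let $\pi$ be a unitary representation affording $\chi$, and put $A=\mathbb E_{s\in S}\,\pi(x^s)$. Then
$$|\chi(x)|^2=|\operatorname{tr}A|^2\le\chi(1)\operatorname{tr}(A^*A)=\chi(1)\,\mathbb E_s\,\chi(x^{-1}x^s)\le\chi(1)^2\varphi(a)^2.\qquad∎$$

Fix a large absolute constant $d_0$. It will be subject to finitely many lower bounds, none depending on the fields or the curves. A simple group $S$ of Lie type over $\mathbb F_q$ has *large rank* if it is classical and its natural module $V$ has dimension $d\ge d_0$. Otherwise it has *bounded rank*.

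In large rank, $V=\mathbb F_Q^d$, where $Q=q^2$ for unitary groups and $Q=q$ otherwise. The group $S$ is the image in $\mathrm{PGL}(V)$ of $\tilde S=\mathrm{SL}(V)$, $\mathrm{SU}(V)$, $\mathrm{Sp}(V)$ or $\Omega(V)$. For $x$ in $\mathrm{GL}(V)$ or $\mathrm{PGL}(V)$, let $\nu(x)$ be the codimension of a largest eigenspace over $\overline{\mathbb F}_Q$.

We use the following published results.

- **(F1)** If $S$ has rank $l$, then $\log|S|\asymp l^2\log q$ and $\log D(S)\gg l\log q$ [LS]. In particular, $\log D(S)\gg\sqrt{\log|S|}$.
- **(F2)** For $s\ne1$ we have $\kappa(s)\ll q^{-1/2}$ [Gl].
- **(F3)** For classical $S$ we have $\kappa(s)\le q^{-\sqrt{\nu(s)}/481}$ [LST, Theorem 1.2.1].
- **(F4)** In large rank, every automorphism of $S$ is induced by a semilinear bijection $V\to V$ or, when $\tilde S=\mathrm{SL}(V)$, by a semilinear bijection $V\to V^*$. The automorphisms induced by linear maps $V\to V$ form the subgroup $N_{\mathrm{PGL}(V)}(S)$, of index at most $2\log_2Q$ [KL, Chapter 2].
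- **(F5)** Let $V_0\le V$ have dimension $i\le(d-3)/2$. Every orbit on $V\setminus V_0$ of the pointwise stabilizer of $V_0$ in $\tilde S$ has size at least $Q^{d-i-2}$. Here $\Omega(V)$ is to be replaced by $\mathrm{SO}(V)$ when $q$ is odd [LT, Lemma 2.4].

In large rank, put
$$\tau=16\lceil\sqrt d\,\rceil,\qquad \mathcal N=\{a\in N_{\mathrm{PGL}(V)}(S):1\le\nu(a)\le\tau\}.$$
In bounded rank, put $\mathcal N=\emptyset$.

**Lemma 3.** *In large rank, every $a\in\operatorname{Aut}(S)$ outside $\mathcal N\cup\{1\}$ satisfies $|a^S|\ge Q^{\tau d/4}$.*

*Proof.* Put $t=\tau/2$, and let $x$ be a semilinear map inducing $a$. We first find $v_1,\dots,v_t\in V$ such that the $\tilde S$-orbit of
$$\omega=(v_1,\dots,v_t,xv_1,\dots,xv_t)$$
has size at least $Q^{2td-6t^2}$.

Suppose $x$ maps $V$ to $V^*$, and take any independent $v_i$. If $u$ fixes $\omega$, then $u-1$ kills the $v_i$ and has image in $\bigcap\ker(xv_i)$. So the stabilizer has order at most $Q^{(d-t)^2}$. As $|\mathrm{SL}(V)|\ge Q^{d^2-2}$, the orbit is large enough.

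Suppose $x$ maps $V$ to $V$. Choose a maximal family $v_1,\dots,v_e$ such that the $2e$ vectors $v_i,xv_i$ are independent, and let $V_0$ be their span. Assume $e<t$. By maximality, each $v\notin V_0$ satisfies $xv\equiv\lambda(v)v\pmod{V_0}$ for some scalar $\lambda(v)$. Additivity gives $\lambda(v)=\lambda(v')$ whenever $v,v'$ are independent modulo $V_0$. Hence $\lambda$ is constant and $(x-\lambda)V\subseteq V_0$.

Since $x$ is surjective, $\lambda\ne0$. Applying the congruence to scalar multiples of $v$ then shows that $x$ is linear. Thus $\nu(x)\le2e\le\tau$, a contradiction. So $e\ge t$, and (F5) gives an orbit of size at least
$$\tfrac12\prod_{i=0}^{2t-1}Q^{d-i-2}\ge Q^{2td-6t^2}.$$

The preimage of $C_S(a)$ in $\tilde S$ commutes with $x$ up to scalars. It therefore has a subgroup $K$ of index less than $Q$ that commutes with $x$. The $K$-orbit of $\omega$ has size at most $Q^{td}$, because its members are determined by their first $t$ entries. Since $|\tilde S\omega|\le[\tilde S:K]\,|K\omega|$, we get
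$$|a^S|\ge Q^{td-6t^2-1}\ge Q^{td/2}$$
for $d\geq d_0$. ∎

**Lemma 4.** *There are absolute constants $0<\rho<1$ and $c_1>0$ such that $\varphi(a)\le\rho$ for $a\in\mathcal N$, and*
$$\varepsilon(S):=\max_{a\notin\mathcal N\cup\{1\}}\varphi(a)\ll\exp\big(-c_1(\log|S|)^{1/8}\big).$$

*Proof.* For random $s\in S$, the element $a^{-1}a^s$ is uniformly distributed on a subset of $S$ of size $|a^S|$. If $a\ne1$, this size is at least $\mu(S)$. In bounded rank, (F2) gives $\varphi(a)^2\ll\mu(S)^{-1}+q^{-1/2}$, which suffices by (F1).

In large rank, (F3) gives $\varphi(a)^2\le(1+2^{-1/481})/2=:\rho^2$ for all $a\ne1$.

An element of $S$ with $\nu\le\tau/16<d/2$ has a lift $1+A\in\mathrm{GL}(V)$ with $\operatorname{rank}A\le\tau/16$. There are at most $Q^{\tau d/8}$ such matrices $A$. For $a\notin\mathcal N\cup\{1\}$, Lemma 3 and (F3) therefore give
$$\varphi(a)^2\le Q^{-\tau d/8}+q^{-d^{1/4}/481}.$$
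Finally, $d^{1/4}\log q\gg(\log|S|)^{1/8}$. ∎

## 4. Invariants of inertia groups

In this section $V=\mathbb F_Q^d$ has characteristic $r\neq p$. Put
$$U=\operatorname{End}(V),\qquad W_m=U^{\otimes m},\qquad b_m=b_{W_m}.$$
The modules $W_m$ are self-dual $\mathrm{PGL}(V)$-modules. When computing dimensions we extend scalars to $\overline{\mathbb F}_r$.

The first lemma deals with unipotent elements of inertia groups, which Brauer characters do not detect.

**Lemma 5.** *Let $P\le\mathrm{GL}(V)$ be a $p$-group normalized by a unipotent element $w$ with $\operatorname{rank}(w-1)\le\tau$. Put $M=[P,\langle w\rangle]$. Then $\operatorname{codim}V^M\le6\tau$.*

*Proof.* The Brauer character $\beta$ of $V|_P$ is an ordinary character. Let $\theta$ be an irreducible constituent, afforded by $\pi$, and put $A_\theta=\mathbb E_{x\in P}\,\theta(x^{-1}x^w)$. If $M\le\ker\theta$, then $A_\theta=\theta(1)$. We claim that otherwise $0\le A_\theta\le\theta(1)/4$.

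If $\theta$ is not $w$-invariant, then $\mathbb E_x\,\pi(x^{-1})\pi(x^w)$ intertwines inequivalent irreducible representations, so $A_\theta=0$.

If $\theta$ is $w$-invariant, Glauberman's theorem [I, Theorem 13.6] gives an extension $\hat\theta$ to $P\langle w\rangle$ such that $\hat\theta(w)$ is, up to sign, the degree of an irreducible character of $C_P(w)$. So $|\hat\theta(w)|$ and $\theta(1)$ are both powers of $p$. They are unequal, since otherwise $w$ would act as a scalar and $M$ would act trivially. Schur's lemma now gives $A_\theta=|\hat\theta(w)|^2/\theta(1)\le\theta(1)/4$, proving the claim.

Each $x^{-1}x^w$ fixes a subspace of codimension at most $2\tau$ pointwise. Hence
$$d-4\tau\le\mathbb E_x\operatorname{Re}\beta(x^{-1}x^w)\le d-\tfrac34\operatorname{codim}V^M.\qquad∎$$

**Lemma 6.** *Let $J\le\mathrm{PGL}(V)$ be of inertia type, and suppose $36m\tau\le d$. Let $\sigma$ be the number of $x\in J$ with $1\le\nu(x)\le\tau$. Then*
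$$b_m(J)\ge(1-36m\tau/d)\,\sigma\ge0.$$

*Proof.* The preimage $\tilde J$ of $J$ in $\mathrm{GL}_d(Q)$ has a normal Sylow $p$-subgroup $P$. The quotient is central-by-cyclic, hence abelian. So $\tilde J=P\rtimes A$ with $A$ abelian. The Sylow $r$-subgroup $\langle u\rangle$ of $A$ is cyclic, and $\tilde J=R\rtimes\langle u\rangle$ with $R$ of order prime to $r$.

Taking powers does not increase $\nu$, and the subgroups of $\langle u\rangle$ form a chain. So the elements of $\langle u\rangle$ with $\nu\le\tau$ form a subgroup $\langle w\rangle$. The normal subgroup $\tilde J_1=R\langle w\rangle$ contains every $x\in\tilde J$ with $\nu(x)\le\tau$, because the $r$-part of such an $x$ is conjugate into $\langle w\rangle$.

On the $\tilde J_1$-invariants of $W_m$, the element $u$ is unipotent, with Jordan blocks of size at most $[\tilde J:\tilde J_1]$. Hence $b_m(J)\ge b_m(J_1)$, where $J_1$ is the image of $\tilde J_1$. We may thus assume $\tilde J=R\langle w\rangle$.

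If $w=1$, then $r\nmid|\tilde J|$. With $\beta$ the Brauer character of $V$,
$$b_m(J)=\sum_{1\ne x\in J}|\beta(x)/d|^{2m}\ge\sigma(1-2\tau/d)^{2m},$$
which suffices.

Suppose $w\ne1$, so that $\sigma\ge1$. The group $M=[P,\langle w\rangle]$ is normal in $\tilde J$, and $w$ is central modulo $M$. Thus $V^M$ is a direct summand of the $\tilde J$-module $V$, and $w-1$ is a $\tilde J$-endomorphism of $V^M$. Let $V'$ and $V''$ be its kernel and cokernel. Lemma 5 gives $\dim V'\ge d-7\tau$.

The modules $V'$ and $V''$ have the same composition factors. Both are modules for $\tilde J/M\langle w\rangle$, which has order prime to $r$, so they are isomorphic. Therefore $\operatorname{End}(V')\cong\operatorname{Hom}(V'',V')$ embeds in $U$.

Let $\beta'$ be the Brauer character of $V'$ on $\tilde J/M\langle w\rangle$, inflated to $\tilde J$. If $\nu(x)\le\tau$, then $|\beta'(x)|\ge\dim V'-2\tau\ge d-9\tau$. Consequently
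$$b_m(J)+1\ge\sum_{x\in J}|\beta'(x)/d|^{2m}\ge(\sigma+1)(1-18m\tau/d).$$
Since $\sigma+1\le2\sigma$, the lemma follows. ∎

**Lemma 7.** *If $J\le\mathrm{PGL}(V)$ is of inertia type, then $\dim W_4^J\ge2\log_2d$.*

*Proof.* Write $J=P\rtimes C$. Choose normal subgroups $1=P_0<\dots<P_e=P$ of $P$ with successive indices $p$. The group $P_i/P_{i-1}$ is central in $P/P_{i-1}$, so its eigenspaces on $U^{P_{i-1}}$ are $P$-submodules. Let $a_i$ be the number of nontrivial characters of $P_i/P_{i-1}$ that occur.

The Brauer character of $U$ is nonnegative on $P$. So none of these eigenspaces has larger dimension than the fixed space $U^{P_i}$. Hence
$$\dim U^{P_{i-1}}\le(1+a_i)\dim U^{P_i}\le2^{a_i}\dim U^{P_i}.$$
The composition length $\lambda$ of $U|_P$ is at least $\sum a_i+\dim U^P$. Thus $d^2\le2^{\sum a_i}\dim U^P\le2^\lambda$.

Since $U|_P$ is semisimple, $B=(U\otimes U)^P\cong\operatorname{End}_P(U)$ has dimension at least $\lambda$. It is a self-dual $C$-module, so
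$$W_4^J\supseteq(B\otimes B)^C\cong\operatorname{End}_C(B).$$
As $C$ is cyclic, the last space is the centralizer of a single matrix. Its dimension is therefore at least $\dim B\ge2\log_2d$. ∎

By contrast, the classical group itself has boundedly many invariants.

**Lemma 8.** *Let $S$ have large rank, let $S\le\Gamma\le\mathrm{PGL}(V)$, and let $m\le13$. Then $\dim W_m^\Gamma+\dim(W_m)_\Gamma\le B_0:=2\cdot54^{26}$.*

*Proof.* Choose a basis of $V$ consisting of $e_1,f_1,\dots,e_n,f_n$ and at most two further vectors. If $V$ carries a form, take the $(e_i,f_i)$ to be mutually orthogonal hyperbolic pairs, orthogonal to the remaining vectors. The group $\mathrm{Alt}(n)$ permuting the pairs is perfect, so it lies in $\tilde S$.

For this subgroup, $W_m$ is the permutation module on $2m$-tuples of basis vectors. Every tuple can be moved to one involving only indices at most $2m$. So there are at most $(4m+2)^{2m}$ orbits. This bounds the dimensions of both invariants and coinvariants. ∎

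## 5. Substitutes for the gap 1/42

**Proposition 9.** *Let $S$ be a cross-characteristic group of large rank, and let $S\le\Gamma\le\mathrm{PGL}(V)$. If $\Gamma$ acts faithfully on a curve of genus at least 2, then $\Delta_\Gamma\ge d^{-24}$.*

*Proof.* Suppose some inertia group $I=\Gamma_{z,0}$ has order at least $d^8$. Apply Lemma 1 to $W_4$. All terms on the left are nonnegative by Lemma 6. Keep only the $|\Gamma|/|I|$ terms with $i=0$ at points of the orbit of $z$. Lemmas 7 and 8 give
$$\Delta_\Gamma\ge\frac{\dim W_4^I-B_0}{d^8}-\frac1{|I|}\ge\frac{2\log_2d-B_0-1}{d^8}\ge d^{-8}$$
for $d\geq d_0$.

Now suppose all inertia groups have order less than $d^8$. If there are at most three branch points, (1) shows that $\Delta_\Gamma$ is a positive rational number with denominator at most $d^{24}$. If there are at least four, then $\Delta_\Gamma\ge1/6$, because $\Delta_\Gamma>0$ and each $\delta_y$ is either $1/2$ or at least $2/3$. ∎

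The bounded rank case of the conjecture is due to Guralnick [G]. We include the estimate needed for our quantitative statements.

**Proposition 10.** *For each $n$ there is $c(n)>0$, independent of $p$ and $r$, with the following property. If a finite group $G\le\mathrm{GL}_n(\overline{\mathbb F}_r)$, with $r\neq p$, acts faithfully on a curve of genus at least 2, then $\Delta_G\ge c(n)$.*

*Proof.* Here "bounded" means bounded in terms of $n$. Let $I=P\rtimes C$ be an inertia group. The representation of $P$ lifts to characteristic zero. By Jordan's theorem, $P$ has an abelian subgroup of bounded index. By the Chermak–Delgado theorem, it has a characteristic abelian subgroup $A$ of bounded index.

The group $C$ permutes the at most $n$ characters of $A$ occurring in the representation, and the kernel of this action centralizes $A$. So $I$ has an abelian subgroup of bounded index. Hence there is a positive integer $B=B(n)$ divisible by all irreducible character degrees of $I$.

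Let $v>0$ be a jump of the upper ramification filtration. An irreducible character $\theta$ of $I/I^{v+}$ that is nontrivial on $I^v$ has Swan conductor $v\theta(1)$. This is an integer by Artin's theorem [S, VI §2], so $v\in B^{-1}\mathbb Z$. Therefore
$$\delta_y=1-\frac1{|I|}+\int_0^\infty\Big(1-\frac1{|I^v|}\Big)dv=1-\frac1{|I|}+\frac1B\sum_{j\ge1}\Big(1-\frac1{|I^{j/B}|}\Big). \tag{2}$$
It follows that
$$B\Delta_G=B(2h-2)+\sum_{j=1}^e(1-1/n_j)$$
for some integers $n_j\ge2$. If $0<\Delta_G<1$, then $e<6B$. So $B\Delta_G$ is a bounded integer minus a sum of fewer than $6B$ unit fractions.

Such sums admit no infinite strictly increasing sequence: pass to a subsequence in which the number of terms is constant and each denominator is nondecreasing. Hence the positive values of $\Delta_G$ cannot tend to zero. ∎

## 6. Almost simple groups

**Proposition 11.** *Let $S$ be a sufficiently large cross-characteristic group, and let $S\le G\le\operatorname{Aut}(S)$ act faithfully on a curve $Z$. Then*
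$$\Delta_G\gg(\log|S|)^{-12}\qquad\text{and}\qquad E_G(\varphi)\gg\Delta_G.$$

*Proof.* Automorphism groups of curves of genus 1 are solvable. By Dickson's theorem, the nonabelian finite simple subgroups of $\mathrm{PGL}_2(k)$ are among $\mathrm{Alt}(5)$ and the groups $\mathrm{PSL}_2(p^a)$. Only finitely many simple groups are of Lie type in two characteristics. So $g(Z)\ge2$.

By (1), we have $|G|^{-1}\sum_{x\ne1}L(x)\le\Delta_G+2$. Lemma 4 then gives
$$E_G(\varphi)\ge\Delta_G-\frac{\rho}{|G|}\sum_{x\in\mathcal N\cap G}L(x)-\varepsilon(S)(\Delta_G+2). \tag{3}$$
We will show that
$$\Delta_G\gg(\log|S|)^{-12},\qquad \frac{\rho}{|G|}\sum_{x\in\mathcal N\cap G}L(x)\le\frac{1+\rho}2\,\Delta_G. \tag{4}$$
Since $\varepsilon(S)$ decays faster than every power of $1/\log|S|$, (3) and (4) imply $E_G(\varphi)\ge(1-\rho)\Delta_G/4$ for large $|S|$.

Suppose $S$ has bounded rank. Then $\mathcal N$ is empty, $S$ has a faithful representation of bounded dimension in characteristic $r$, and $[G:S]\ll\log|S|$. As $\Delta_G=\Delta_S/[G:S]$, Proposition 10 gives (4).

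Suppose $S$ has large rank, and put $\Gamma=G\cap N_{\mathrm{PGL}(V)}(S)$. Proposition 9 and (F4) give
$$\Delta_G=\frac{\Delta_\Gamma}{[G:\Gamma]}\ge\frac1{2d^{24}\log_2Q}\gg(\log|S|)^{-12}.$$
By the definition of $L$,
$$\sum_{z,i}|\Gamma_{z,i}\cap\mathcal N|=\sum_{x\in\mathcal N\cap G}L(x).$$
Apply Lemmas 1, 6 and 8 to $\Gamma$ and $W_{13}$, and then use Proposition 9 again:
$$\Big(1-\frac{468\tau}d\Big)\frac1{|\Gamma|}\sum_{x\in\mathcal N\cap G}L(x)\le\Delta_\Gamma+\frac{B_0}{d^{26}}\le\Big(1+\frac{B_0}{d^2}\Big)\Delta_\Gamma.$$
Both factors in parentheses tend to 1 as $d\to\infty$. The constant $\rho<1$ does not depend on $d_0$. Dividing by $[G:\Gamma]$ therefore gives the second part of (4), provided $d_0$ is large enough. ∎

**Proof of Theorem C.** The bound on $\Delta$ is part of Proposition 11. By Clifford's theorem, $\chi|_S$ has no trivial constituent, so Lemma 2 gives $|\chi|\le\chi(1)\varphi$. Hence
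$$\Big|\frac{E_G(\chi)}{\chi(1)}-\Delta\Big|\le\frac1{|G|}\sum_{x\ne1}L(x)\varphi(x)=\Delta-E_G(\varphi).$$
Now apply (E1) and Proposition 11. ∎

## 7. Arbitrary covers

Guralnick [G] gives a reduction of his conjecture to almost simple groups. We prove a reduction that retains the quantitative bound.

**Lemma 12.** *Let $G$ be a primitive permutation group on a set $\Omega$ of size $n$. Let $N=T_1\times\dots\times T_t$ be a minimal normal subgroup, with each $T_i$ isomorphic to a nonabelian simple group $T$, and put $D=D(T)$. Then $n\ge t\mu(T)$.*

*Let $f(x)$ be the proportion of points fixed by $x\in G$, and let $j$ be the number of factors $T_i$ not normalized by $x$.*

1. *If $j=0$, then $f(x)\le D^{-1}+(1-D^{-1})\varphi(x|_{T_i})$ for every $i$.*
2. *If $j>0$, then $f(x)\le\min\{1/2,\ 8/(Dj)\}$.*

*Proof.* For $B\subseteq\{1,\dots,t\}$, put $T_B=\prod_{i\in B}T_i$. Since $N$ is transitive, all $T_B$-orbits have the same size $n_B$. The kernels of $T_B$ on these orbits are conjugate under $N$ and normal in $N$. So they coincide and are trivial.

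The least degree of a faithful permutation representation of $T^b$ is $b\mu(T)$ [EP]. Thus $n_B\ge|B|\mu(T)$, and in particular $n\ge t\mu(T)$.

(1) The $T_i$-invariants in $\mathbb C^\Omega$ have dimension $n/n_{\{i\}}\le n/D$. Apply Lemma 2 to their orthogonal complement.

(2) Let $A\subseteq\{1,\dots,t\}$ omit at least one index from every cycle of $x$ on the factors, including cycles of length one. Decompose $\mathbb C^\Omega$ into $N$-isotypic components $M_\theta$, where $\theta=\theta_1\otimes\dots\otimes\theta_t$. Only the $x$-invariant $\theta$ contribute to the trace of $x$.

On such a component, $x$ is the tensor product of a unitary map on the multiplicity space and an intertwiner on the space of $\theta$. By Schur's lemma, the intertwiner can be taken to be a tensor product of unitary maps between the spaces of the $\theta_i$, permuted as $x$ permutes the factors. Its trace is a product of one trace for each cycle. Hence
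$$|\operatorname{tr}(x|M_\theta)|\le\dim M_\theta\prod_{i\in A}\theta_i(1)^{-1}\le\dim M_\theta\cdot D^{-\#\{i\in A:\ \theta_i\ne1\}}.$$

The last factor is the eigenvalue on $M_\theta$ of the operator $\prod_{i\in A}(D^{-1}+(1-D^{-1})e_i)$, where $e_i$ is the projection onto $T_i$-invariants. The projection $\prod_{i\in B}e_i$ has trace $n/n_B$. Summing over $\theta$ gives
$$f(x)\le\mathbb E_B\,(1/n_B),$$
where $B\subseteq A$ contains each index independently with probability $1-1/D$.

Taking $|A|=1$ gives $f(x)\le\frac13+\frac23\cdot\frac15<\frac12$.

Next take $A$ maximal, so that $a=|A|\ge j/2$. For $B\ne\emptyset$ we have $n_B\ge D(|B|+1)/2$. The binomial distribution satisfies
$$\mathbb E\,\frac1{|B|+1}\le\frac1{(a+1)(1-1/D)}\le\frac3{2a}.$$
So $f(x)\le D^{-a}+3/(Da)\le4/(Da)\le8/(Dj)$. ∎

**Proof of Theorem A.** Put $\gamma=\max\{g(X),25\}$. Call a cover *admissible* if $S$ is a composition factor of its monodromy group and either

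- its genus is at most $\gamma$, or
- its degree is odd and its genus is at most $\gamma+1$.

The given cover is admissible. Choose an admissible cover $X'\to Y'$ of least degree $n$. Let $g'$ be its genus, $Z$ its Galois closure, and $G\le\operatorname{Sym}(\Omega)$ its monodromy group. Let $f(x)$ be the proportion of points of $\Omega$ fixed by $x$, so that $E_G(f)=(2g'-2)/n$.

*Step 1: $G$ is primitive.* Otherwise the cover factors nontrivially as $X'\to X''\to Y'$. The kernel of $G$ on the corresponding blocks is a subdirect product of copies of a normal subgroup of the monodromy group of $X'\to X''$. So $S$ is a composition factor of the monodromy group of one of the two factors. That factor has genus at most $g'$ and degree a proper divisor of $n$. It is therefore admissible, a contradiction.

Let $N$ be a minimal normal subgroup of $G$.

*Step 2: $N$ is nonabelian.* Suppose $N$ is abelian. Then it is elementary abelian of order $n$, and $G/N$ acts faithfully and irreducibly on it. The group $S$ is a composition factor of $G/N$.

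Each $x\in G$ fixes either $0$ or $|C_N(x)|$ points of $\Omega$. Use (E1) and (E3) to compare $\Omega$ with the conjugation action on $N$. This gives
$$\sum_O(g_O-1)\le g'-g(Y')\le g',$$
where $O$ runs over the orbits of nonzero vectors and $g_O$ is the genus of the corresponding cover of $Y'$. Each $O$ spans $N$, so each of these covers has monodromy group $G/N$. There are three cases.

- There are at least two orbits. Then some $g_O\le1+g'/2\le\gamma$.
- There is one orbit and $n$ is even. Then $|O|=n-1$ is odd, and $g_O\le g'+1\le\gamma+1$.
- There is one orbit and $n$ is odd. The kernel of $G/N$ on $O/\{\pm1\}$ consists of scalars, so $S$ is still a composition factor for this action. By Riemann–Hurwitz for a double cover, the corresponding genus is at most $1+(g_O-1)/2\le1+g'/2\le\gamma$.

Each case gives an admissible cover of smaller degree, a contradiction.

Now write $N=T_1\times\dots\times T_t$ as in Lemma 12, and put $G_1=N_G(T_1)$ and $g_1=g(Z/G_1)$. Let $F_0(x)=(t-j)/t$ be the proportion of factors normalized by $x$. Then $E_G(F_0)=(2g_1-2)/t$.

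*Step 3: $T\cong S$.* In a primitive group, $C_G(N)$ is trivial or isomorphic to $N$ [DM, Theorem 4.3B]. Also, $\operatorname{Out}(T)$ is solvable, by the classification of finite simple groups. So if $T\not\cong S$, then $S$ is a composition factor of the group induced by $G$ on the $t$ factors. This is the monodromy group of $Z/G_1\to Y'$, a cover of degree $t<n$.

Put $\eta=\min\{1/2,6/t\}$. We claim that
$$f\le(1-\eta)F_0+\eta.$$
If $j=0$, the right side is 1. If $0<j\le t/2$, it is at least $1/2$, and Lemma 12(2) applies. If $j>t/2$, Lemma 12(2) gives $f(x)\le\eta$. This proves the claim.

By (E3) and $E_G(1)\ge-2$,
$$(1-\eta)(g_1-1)\le\frac tn(g'-1)+t\eta\le\frac{g'}5+6.$$
Thus $g_1\le13+2g'/5\le\gamma$, contradicting minimality.

*Step 4: the bound.* The group $\bar G=G_1/C_G(T_1)$ is almost simple with socle $S$, and it acts faithfully on $Z/C_G(T_1)$. Inflate $\varphi$ from $\bar G$ to $G_1$, and put $F=t^{-1}\operatorname{Ind}_{G_1}^G\varphi$. By the induction formula and (E2),
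$$F(x)=\frac1t\sum_{i:\ T_i^x=T_i}\varphi(x|_{T_i}),\qquad E_G(F)=\frac1tE_{\bar G}(\varphi).$$
Put $\alpha=8/D(S)$, which is less than $1/2$ for large $|S|$. We claim that
$$f\le\Big(1-\alpha-\frac\alpha t\Big)F+\alpha F_0+\frac\alpha t. \tag{5}$$
If $j=0$, this follows by averaging Lemma 12(1) over $i$, since $F\le1$. If $j>0$, the right side is at least $\alpha(t-j+1)/t\ge\alpha/j$, and Lemma 12(2) applies.

Both sides of (5) equal 1 at the identity. Apply (E3), using $E_G(F_0)\ge-2/t$, $E_G(1)\ge-2$ and $E_{\bar G}(\varphi)>0$:
$$2\gamma\ge2g'-2\ge\frac nt\Big((1-2\alpha)E_{\bar G}(\varphi)-4\alpha\Big).$$
Here $n/t\ge\mu(S)$ by Lemma 12, and $E_{\bar G}(\varphi)\gg(\log|S|)^{-12}$ by Proposition 11. By (F1), $\alpha$ decays faster than every power of $1/\log|S|$. Therefore, for large $|S|$,
$$\gamma\gg\frac{\mu(S)}{(\log|S|)^{12}}.$$
The right side tends to infinity with $|S|$, again by (F1). So for $|S|\ge C_0$ we have $\gamma>25$, which means $\gamma=g(X)$. ∎

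**Proof of Corollary B.** By Theorem A and (F1), a cross-characteristic composition factor $S$ in genus at most $g$ satisfies $\log|S|\ll\log^2(g+2)$, uniformly in $p$. Let $\mathcal E(g)$ consist of the simple groups satisfying this bound, together with the sporadic groups. The classification of finite simple groups completes the proof. ∎

## 8. Two complements

**The denominator in Theorem A cannot be replaced by a constant.** Let $p$ be odd, and let $d\geq 3$ be odd and prime to $p$. For large primes $r\equiv1\pmod{4p}$, the rank $d$ Kloosterman sheaf modulo $r$ has geometric monodromy group $\mathrm{SL}_d(r)$ (Gabber; see [PG]). It is lisse on $\mathbb G_m$ and tame at $0$, and all its breaks at $\infty$ equal $1/d$.

By (1) and the first equality in (2), the associated Galois cover has $\Delta<1/d$. Put $S=\mathrm{PSL}_d(r)$, and let $X$ be the quotient of this cover by a subgroup of index $\mu(S)$ containing the centre. Then $X\to\mathbb P^1$ has monodromy group $S$, and (E1) gives
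$$g(X)-1<\frac{\mu(S)}{2d}.$$
So $g(X)/\mu(S)$ can be arbitrarily small, even for fixed $p$.

**Rigid local systems.** Katz and Tiep [KT] classified the finite almost quasisimple monodromy groups of hypergeometric sheaves. Theorem C gives a restriction valid for all cohomologically rigid local systems.

**Corollary 13.** *Let $\mathcal F$ be an irreducible $\ell$-adic local system on a dense open subset of $\mathbb P^1_k$, with inclusion $j$, and suppose $H^1(\mathbb P^1,j_*\operatorname{End}\mathcal F)=0$. Suppose its projective monodromy group $G$ is finite and almost simple, with socle $S$ of Lie type and $|S|\ge C_0$. Then $S$ has characteristic $p$.*

*Proof.* Let $Z\to\mathbb P^1$ be the associated $G$-cover. Then
$$H^1(\mathbb P^1,j_*\operatorname{End}\mathcal F)=(H^1(Z)\otimes\operatorname{End}\mathcal F)^G.$$
The group $S$ acts nontrivially on $\operatorname{End}\mathcal F$. If $S$ were a cross-characteristic group, this space would be nonzero by Theorem C. ∎
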